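# Blow-up of the total variation for the one-dimensional compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an ideal gas with $1<\gamma\le 1.01$ we construct Lipschitz initial data whose entropy solution stays bounded and away from vacuum, but whose density has infinite total variation after a finite time. No entropy solution of bounded variation exists beyond that time. For every $\gamma\ge1$, including the multiphase model of Amadori and Corli, we also show that there is no a priori bound on the total variation, even for smooth solutions of arbitrarily small oscillation.

## 1. Introduction

In Lagrangian coordinates the Euler equations of an ideal gas are
$$v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(e+\tfrac12u^2\big)_t+(pu)_x=0,\qquad e=\frac{pv}{\gamma-1}.\tag{1}$$
We write $U$ for the state, $S=\log(pv^\gamma)/(\gamma-1)$ for the entropy, $\theta=pv$ for the temperature and $c=\sqrt{\gamma p/v}$ for the sound speed.

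An *entropy solution* takes values in a compact subset of $\{v>0,\ p>0\}$ and satisfies (1) and $S_t\ge0$ weakly, with the initial datum included in the weak formulation. We call it *regulated* if, for almost every $t$, $U(t,\cdot)$ has one-sided limits at every $x\neq0$. A solution with finite total variation at almost every time is regulated.

### Previous results

Glimm [9] proved global existence for data of small total variation. Nishida [17] removed the smallness assumption for the isothermal $2\times2$ system. Liu [16] and Temple [19] solved (1) when $(\gamma-1)\,\mathrm{TV}$ is small.

Amadori and Corli [1] studied
$$v_t-u_x=0,\qquad u_t+p_x=0,\qquad v=a(x)^2p^{-1/\gamma}\tag{2}$$
with $\gamma=1$, which is the formal limit of (1) as $\gamma\to1$. They obtained uniform BV bounds when a weighted variation of $a$ lies below a threshold that depends on the data and is less than $1/2$. For continuous $a$ this variation is $\mathrm{TV}(\log a)$. They asked whether blow-up can occur without such a condition. See also [2].

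For (1) with small oscillation and large variation, Temple and Young [20] proved a growth bound that depends on a length scale of the data. For general large BV data, Schochet [18] proved local existence under a *finiteness condition* on the Riemann problems at the jumps. Lewicka [14] proved local well-posedness under a related condition. These linearized conditions can fail for $\gamma$ close to $1$.

On the negative side, Joly, Métivier and Rauch [11] found $3\times3$ systems with arbitrarily large amplification of the variation. Jenssen [10] found a system with finite-time blow-up, but it has no strictly convex entropy. For the $p$-system, Bressan, Chen and Zhang [4] produced blow-up of front-tracking approximations with inexact wave speeds. To my knowledge, no example of BV blow-up was known for an exact entropy solution of a physical system; see Bressan's survey [3, §4].

### New results

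**Theorem 1 (blow-up).** *Let $1<\gamma\le1.01$. There is a Lipschitz datum at $t=-1$, isentropic and constant near $x=\pm\infty$, for which (1) has an entropy solution on $[-1,\infty)\times\mathbb R$ with the following properties.*

1. *$U$ is locally Lipschitz for $t<0$, and $\sup_{t\le0}\mathrm{TV}\,U(t)<\infty$.*
2. *The variations of $p(t)$ and $u(t)$ are bounded uniformly in $t$.*
3. *$\mathrm{TV}\big(v(t);(-y,0)\big)=\infty$ for all $t>0$ and $y>0$.*
4. *On every interval $[-1,t_1)$ it is the only regulated entropy solution with this datum.*

*In particular, no BV entropy solution with this datum exists beyond $t=0$.*

Theorem 1 follows from a converse to Schochet's theorem. To a Riemann solution made of a shock, a contact discontinuity and a shock we attach, in §2, a spectral radius $\varrho$. For this pattern the finiteness condition reads $\varrho<1$.

**Theorem 2 (the finiteness condition is necessary).** *Suppose the Riemann problem $(U_-,U_+)$ has a shock–contact–shock solution with $\varrho\ge1$. For every $\eta>0$ there is a datum $U_0$ with*
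$$U_0=U_-\ \text{ on }x<0,\qquad U_0(0+)=U_+,\qquad \mathrm{TV}\big(U_0;(0,\infty)\big)<\eta,$$
*which has a unique regulated entropy solution on each interval $[0,t_1)$, $t_1\le\infty$. This solution has properties 2 and 3 of Theorem 1. Patterns with $\varrho\ge1$ exist if and only if*
$$\gamma<\gamma_*:=1+\frac1{33+24\sqrt2}=1.0149\ldots$$

The last result covers all exponents. For $\gamma>1$, smooth solutions of (2) solve (1) with $S=\frac{2\gamma}{\gamma-1}\log a$.

**Theorem 3 (no a priori BV bound).** *Let $\gamma\ge1$, $\eta>0$ and $V<\infty$. There is a $C^\infty$ solution of (2) on $[0,1]\times\mathbb R$, constant near $x=\pm\infty$, such that $|a-1|+|p-1|+|u|\le\eta$ everywhere and*
$$\mathrm{TV}(\log a)=\pi,\qquad \mathrm{TV}(p,u)(0)\le\eta,\qquad \mathrm{TV}\,u(1)\ge V.$$

Thus the uniform estimates of [1, 16, 19] fail without their smallness hypotheses, and the length scale in [20] cannot be removed. By [21], the results also hold in Eulerian coordinates.

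In Theorem 1 the variation is bounded up to the critical time and infinite immediately afterwards. We do not decide whether finite-time blow-up occurs for $\gamma\ge\gamma_*$, for the model of [1], or for the $p$-system.

### Mechanism

Sound is trapped between two strong shocks and splits each time it meets the contact. Its energy decays, so the solution remains piecewise Lipschitz. When $\varrho\ge1$, however, the absolute amplitudes of the reflection paths have infinite sum.

In the linearized problem many paths arrive simultaneously and cancel. We show that genuine nonlinearity separates their arrival times, so that a suitable weak compression wave suffers almost no cancellation. Every reflection at a shock leaves a permanent trace in the entropy, and these traces add up.

A related contrast between stability in Hilbert norms and instability in other norms appears in boundary control [5].

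### Classical facts used

**(C1)** A piecewise smooth solution with Lax shocks and a contact continues as a piecewise smooth solution as long as the fronts stay apart and nondegenerate, the states stay in a compact set, and the first derivatives stay bounded. The same holds for smooth solutions of Cauchy problems and of noncharacteristic mixed problems with compatible data. On a fixed interval of evolution, a small $C^2$ perturbation of the data of a smooth solution produces a perturbation of the same order. See [15].

**(C2)** A Lipschitz solution is unique among entropy solutions. This holds locally, on cones of sufficiently large speed [6, 7].

## 2. Reflection coefficients

Put $\kappa=(\gamma-1)/(\gamma+1)$. Consider a shock with velocity $\pm\sigma$ that runs into a state $U_f$ and has pressure $p\ge p_f$ behind it. The Rankine–Hugoniot relations give
$$\sigma^2=\frac{p+\kappa p_f}{(1-\kappa)v_f},\qquad v=v_f\,\frac{\kappa p+p_f}{p+\kappa p_f},\qquad u=u_f\pm\frac{p-p_f}{\sigma}.\tag{3}$$
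Let $q=p_f/p$, $M=\sigma/c$ and $\zeta=c\,|du/dp|$, where $c$ is the sound speed behind the shock and $U_f$ is held fixed. Then
$$M^2=\frac{\kappa+q}{1+\kappa},\qquad \zeta=\frac{1+(1+2\kappa)q}{2M(1+\kappa q)}\in\Big[\frac1{2M},\frac1M\Big].\tag{4}$$
The reflection coefficient of the shock is $R=(1-\zeta)/(1+\zeta)\in(-1,1)$.

A shock–contact–shock pattern has four states $U_-,\bar U_-,\bar U_+,U_+$, separated by the lines $x=-\sigma_-t$, $x=0$ and $x=\sigma_+t$. Let $c_\pm$ be the sound speeds of $\bar U_\pm$, and let $M_\pm,R_\pm$ refer to the two shocks. With indices $i,j\in\{-,+\}$, set
$$d_i=\log\frac{1+M_i}{1-M_i},\qquad r=\frac{c_+-c_-}{c_++c_-},\qquad \mathsf O=\begin{pmatrix}r&\sqrt{1-r^2}\\ \sqrt{1-r^2}&-r\end{pmatrix},\qquad \mathsf N_{ij}=|R_i\mathsf O_{ij}|.$$
We define $\varrho$ as the spectral radius of $\mathsf N$. It lies between the two row sums $|R_\pm|\big(|r|+\sqrt{1-r^2}\big)$.

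**Lemma 4.** *Patterns with $\varrho\ge1$ exist if and only if $\gamma<\gamma_*$.*

*Proof.* As $q\to0$, $\zeta$ tends to $\zeta_0=\sqrt{\gamma/(2\gamma-2)}$. We have $\zeta_0>3+2\sqrt2$ exactly when $\gamma<\gamma_*$. In that case small $q_\pm$ give $|R_\pm|>1/\sqrt2$. The outer specific volumes can be chosen so that $|r|=1/\sqrt2$, and then $\varrho>1$.

Let $\gamma\ge\gamma_*$. If $M\ge1/5$, then $\frac12\le\zeta\le5$. If $M<1/5$, then $\kappa<1/24$ and $2M\zeta\le1+2q<\sqrt{1+q/\kappa}$, which gives $\frac12\le\zeta<\zeta_0$. In both cases $|R|<1/\sqrt2$, so $\varrho<1$. ∎

## 3. Global solutions near a pattern

Fix a shock–contact–shock pattern, and fix $\nu>0$ with $R_\pm^2e^{4\nu d_\pm}<1$. For small $\beta\ge0$, let $U^\beta$ be the state with the entropy of $U_+$, pressure $p_++\beta$ and velocity $u_+-\int_{p_+}^{p_++\beta}dp/c$. A *profile* $\beta(\xi)$ determines the datum
$$U_0(x)=U_-\quad(x<0),\qquad U_0(x)=U^{\beta(\log x)}\quad(x>0).\tag{5}$$
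Translating the profile corresponds to dilating $(t,x)$. Put
$$n_1(\xi)=\sup_{y\le\xi}e^{-\nu(\xi-y)}|\beta'(y)|,\qquad n_2(\xi)=\sup_{y\le\xi}e^{-\nu(\xi-y)}\big(|\beta'|+|\beta''|\big)(y),\qquad n=\sqrt{n_1n_2}.$$
For a small $\delta$ to be fixed below, we call a profile *admissible* if:

- it is smooth and nondecreasing;
- $0\le\beta\le\delta$ and $n\le\delta$;
- it is constant on each of a sequence of intervals tending to $-\infty$.

In the quadrant $x,t\ge0$, the right half of (5) generates the simple wave
$$U^{\rm out}=U^{\beta(\xi)},\qquad e^\xi=x+t\,c\big(U^{\beta(\xi)}\big).\tag{6}$$
Since $\beta'\le\delta$, the function $\xi(t,x)$ is smooth away from the origin, and
$$\xi=\log(x+t)+O(1),\qquad |\nabla\xi|\le \frac C{x+t},\qquad |\nabla^2\xi|\le \frac{C(1+|\beta''(\xi)|)}{(x+t)^2}.$$
For $x<0$ we put $U^{\rm out}=U_-$.

**Proposition 5.** *If $\delta$ is small, every admissible profile gives a global entropy solution with two shocks $s_-(t)<0<s_+(t)$. Outside the shocks it equals $U^{\rm out}$. Between them it is within $C\delta$ of $\bar U_\pm$, the pair $(p,u)$ is locally Lipschitz, the entropy is a function $S(x)$ that is locally Lipschitz on $x\ne0$, and*
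$$t|\nabla(p,u)|+|xS_x|\le C\sup_{\xi\le\log t+C}n(\xi).\tag{7}$$
*If $\beta$ is constant near $-\infty$, the solution is piecewise smooth.*

*Proof.* First let $\beta$ be constant near $-\infty$. For small $t$ the solution between the shocks is then an exact Riemann solution. By (C1), it suffices to improve the bootstrap assumption
$$|U-\bar U_\pm|+t|p_t|+t|u_t|+|xS_x|\le\delta_1,\tag{8}$$
where $\delta\ll\delta_1\ll1$.

*Interior equations.* Between the shocks, $c^{-2}p_t+u_x=0$ and $u_t+p_x=0$. For $k=1,2$ put
$$A_k=c^{-1/2}\partial_t^kp+c^{1/2}\partial_t^ku,\qquad B_k=c^{-1/2}\partial_t^kp-c^{1/2}\partial_t^ku,\qquad \partial_\pm=c^{-1}\partial_t\pm\partial_x.$$
Differentiating in $t$ gives
$$\partial_+A_k=-\tfrac12(\partial_+\log c)B_k+f_k,\qquad \partial_-B_k=-\tfrac12(\partial_-\log c)A_k+f_k,\tag{9}$$
with $|f_1|\le Cp_t^2$ and $|f_2|\le C(|p_tp_{tt}|+|p_t|^3)$. Continuity of $p$ and $u$ at $x=0$ gives
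$$\binom{B_k(0-)}{A_k(0+)}=\mathsf O\binom{A_k(0-)}{B_k(0+)}.\tag{10}$$
In (10)–(12) the coefficients are evaluated at the actual states.

*Shock conditions.* Let $D$ be the derivative along the right shock. Then
$$Dp+cDu=\sqrt c\,(1-M)A_1,\qquad Dp-cDu=\sqrt c\,(1+M)B_1.$$
By (3), $u=\Phi(p,\beta)$ on this shock, with $c\Phi_p=\zeta$. Also $\Phi_\beta<0$, because increasing $\beta$ increases $p_f$ and decreases $v_f$ and $u_f$. Hence
$$(1+M)B_1=R(1-M)A_1+\Gamma\,D\beta,\qquad \Gamma=-\frac{2\sqrt c\,\Phi_\beta}{1+\zeta}>0.\tag{11}$$
Applying $D$ again and using (8) and (9), we get
$$(1+M)^2B_2=R(1-M)^2A_2+O\big(\delta_1t^{-1}(|A_1|+|B_1|)+t^{-2}n_2\big).\tag{12}$$
Here and below $n_k$ is evaluated at $\log t+C$; note that $|D\beta|\le Cn_1/t$. At the left shock the same relations hold with $A$ and $B$ exchanged and no forcing.

*Energy estimate.* Let $\bar c=c_\pm$ for $\pm x>0$, and define
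$$m_k^\pm=(t\mp x/\bar c)^{2k-1+4\nu},\qquad H_k=\int_{s_-}^{s_+}c^{-1}\big(m_k^+A_k^2+m_k^-B_k^2\big)\,dx.$$
The flux $m_k^+A_k^2-m_k^-B_k^2$ is continuous at $x=0$, because $\mathsf O$ is orthogonal.

In the interior, $|\partial_\pm m_k^\pm|\le C\delta_1m_k^\pm/t$. The derivative $S_x$ enters the energy identity only through
$$(m_k^+-m_k^-)(\log c)_xA_kB_k,$$
and $|m_k^+-m_k^-|\le C|x|\,m_k^\pm/t$. By (8), the interior terms therefore contribute at most $C\delta_1H_1/t$ to $H_1'$, and at most $C\delta_1(H_1+H_2)/t$ to $H_2'$.

The outflow through the right shock is $(1-M)m_k^+A_k^2-(1+M)m_k^-B_k^2$. Up to factors $1+O(\delta_1)$ in each term, it equals
$$t^{2k-1+4\nu}\Big[(1-M)^{4\nu}\big((1-M)^kA_k\big)^2-(1+M)^{4\nu}\big((1+M)^kB_k\big)^2\Big].$$
By (11), (12) and the choice of $\nu$, it is at least
$$k_0t^{2k-1+4\nu}(A_k^2+B_k^2)-Ct^{4\nu-1}n_k^2$$
for some $k_0>0$, apart from an error $C\delta_1^2t^{1+4\nu}(A_1^2+B_1^2)$ when $k=2$. That error is absorbed by the outflow for $k=1$. The left shock is treated in the same way.

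Thus $\mathcal H_1=t^{-4\nu}H_1$ and $\mathcal H_2=t^{-4\nu}(H_1+H_2)$ satisfy
$$t\mathcal H_k'\le-3\nu\mathcal H_k+Cn_k^2.$$
They vanish for small $t$. Since $n_k(y)\le e^{\nu(\xi-y)}n_k(\xi)$ for $y\le\xi$, integration gives $\mathcal H_k\le Cn_k^2$.

*Closing the bootstrap.* Apply
$$\|f\|_\infty^2\le Ct^{-1}\|f\|_2^2+2\|f\|_2\|f_x\|_2$$
on $(s_-,s_+)$ to $f=p_t$ and $f=u_t$. The equations convert $f_x$ into time derivatives, so
$$t^2\|(p_t,u_t)\|_\infty^2\le C\sqrt{\mathcal H_1\mathcal H_2}\le Cn^2.$$
In particular $(p,u)$ oscillates by at most $C\delta$ between the shocks. Its two endpoint values lie on transversal shock curves, so it is within $C\delta$ of the intermediate pressure and velocity of the pattern.

Finally, $S(x)$ is a smooth function of the values of $(p,\beta)$ at the time when a shock crosses $x$. This proves (7), and improves (8) to $C\delta\le\delta_1/2$.

For a general admissible profile, apply this result to $\beta(\max\{\xi,\xi_j\})$, where $\xi_j\to-\infty$ lie inside intervals of constancy. The Arzelà–Ascoli theorem gives the limit solution. ∎

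## 4. Uniqueness

We use relative entropy with shifted shocks, following DiPerna [7] and Leger and Vasseur [13].

**Proposition 6.** *Suppose $n(\xi)\to0$ as $\xi\to-\infty$. Then the solution of Proposition 5 is the only regulated entropy solution with datum (5), on any interval $[0,t_1)$.*

*Proof.* Call that solution $U^*$, and let $U$ be another one. Constants may depend on the range of $U$. We write $\varepsilon(t)$ for bounded nonnegative functions that tend to $0$ as $t\to0$. Gronwall's inequality, started at a time tending to $0$, gives
$$0\le f\le Ct\quad\text{and}\quad f'\le\varepsilon(t)f/t\qquad\Longrightarrow\qquad f=0.\tag{13}$$

Define
$$\mathcal E(U|\tilde U)=\tfrac12(u-\tilde u)^2+e-\tilde e+\tilde p(v-\tilde v)-\tilde\theta(S-\tilde S),\qquad Q(U|\tilde U)=(p-\tilde p)(u-\tilde u).$$
On compact sets $\mathcal E$ is comparable to $|U-\tilde U|^2$. Its quadratic part is $\frac12(u-\tilde u)^2+\frac12\tilde c^{-2}(p-\tilde p)^2$ plus a positive multiple of $(S-\tilde S)^2$. Hence, for a large constant $\Lambda$,
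$$|Q|\le\big(\tilde c+\Lambda|U-\tilde U|\big)\,\mathcal E.\tag{14}$$

Suppose $\tilde p,\tilde u$ are Lipschitz and $\tilde S$ is Lipschitz in $t$. From (1) and $S_t\ge0$,
$$\mathcal E_t+Q_x\le-(\tilde u_t+\tilde p_x)(u-\tilde u)-\tilde u_x(p-\tilde p)+\tilde p_t(v-\tilde v)-\tilde\theta_t(S-\tilde S).$$
No $x$-derivative of $\tilde S$ is needed, since the entropy flux is zero. Using $\theta_v=-p_S$ and Taylor's formula, we obtain
$$\mathcal E_t+Q_x\le C|\tilde v_t|\,\mathcal E+C\big(|\tilde u_t+\tilde p_x|+|\tilde v_t-\tilde u_x|+|\tilde S_t|\big)\sqrt{\mathcal E}.\tag{15}$$
Since $U$ is regulated, cutoffs and dominated convergence allow us to integrate (15) up to Lipschitz curves in $\{x\ne0\}$. They also give the Rankine–Hugoniot and entropy conditions along such curves for almost every $t$.

*Step 1: a shock absorbs relative energy.* For $\sigma\ge c_f$, let $U^H(U_f,\sigma)$ be the state (3) behind a right-moving shock. Fix $\tilde\sigma>c_f$ and put
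$$\mathcal D(\sigma)=(Q-\sigma\mathcal E)\big(U^H(U_f,\sigma)\,\big|\,U^H(U_f,\tilde\sigma)\big).$$
Then $\mathcal D(\tilde\sigma)=\mathcal D'(\tilde\sigma)=0$. By the Rankine–Hugoniot relations, $\mathcal D$ is an affine function of $\sigma$ plus $\tilde\theta\,\sigma S(\sigma)$. With $m=\sigma/c_f$, formula (3) gives
$$\sigma S'(\sigma)=4\gamma\,\frac{m^2-1}{2\gamma m^2-(\gamma-1)}\cdot\frac{m^2-1}{(\gamma-1)m^2+2}.$$
For $m>1$ both fractions are positive and have positive derivative. So $(\sigma S)''=S'+(\sigma S')'>0$, and
$$\mathcal D(\sigma)\ge k_0(\sigma-\tilde\sigma)^2,\tag{16}$$
with $k_0>0$ uniform on compact sets of parameters.

*Step 2: the outer regions.* By (C2), $U=U^{\rm out}$ for $|x|\ge Lt$ if $L$ is large. Put $\mathcal V=c(U^{\rm out})+\Lambda|U-U^{\rm out}|$, and let $X_+$ be a Filippov solution of $\dot X_+=\mathcal V(t,X_+)$ with $X_+(0)=0$. Then $X_+$ is comparable to $t$, and for almost every $t$ its speed lies between the two traces of $\mathcal V$.

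By (14), at least one of the two traces of $(Q-\dot X_+\mathcal E)(U|U^{\rm out})$ is nonpositive. By the entropy condition, the right trace does not exceed the left one. So the right trace is nonpositive.

For $x\le Lt$ we have $t|\nabla U^{\rm out}|\le\varepsilon(t)$. Thus (15) and (13), applied to $\int_{X_+}^\infty\mathcal E(U|U^{\rm out})\,dx$, give $U=U^{\rm out}$ for $x>X_+(t)$. It follows that, for almost every $t$,
$$U(t,X_+-)=U^H\big(U^{\rm out}(t,X_+),\dot X_+\big).\tag{17}$$
Indeed, if there is a jump this is the Rankine–Hugoniot relation. If there is none, then $\dot X_+=c(U^{\rm out})$ and (17) again holds. We construct $X_-$ symmetrically.

*Step 3: the inner region.* Put $Y=(X_--s_-,\,X_+-s_+)$ and $\ell_\pm=s_\pm/X_\pm$. On $X_-<x<X_+$, compare $U$ with
$$\tilde U(t,x)=U^*(t,\ell_\pm(t)x)\qquad(\pm x>0).$$
We have $|\ell_\pm-1|+t|\dot\ell_\pm|\le C(|\dot Y|+|Y|/t)$. Therefore (7) gives
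$$|\tilde v_t|\le\frac{\varepsilon}{t},\qquad |\tilde u_t+\tilde p_x|+|\tilde v_t-\tilde u_x|+|\tilde S_t|\le\frac\varepsilon t\Big(|\dot Y|+\frac{|Y|}t\Big).$$

The values of $U^{\rm out}$ at $X_+$ and at $s_+$ differ by at most $\varepsilon|Y|/t$. Since $Q$ and $\mathcal E$ vanish to second order at $\tilde U$, replacing one value by the other in (17) changes the outflow by at most $\varepsilon(|Y|/t)(|\dot Y|+|Y|/t)$. By (16), the total outflow through the two curves is at least $2k_1|\dot Y|^2-\varepsilon|Y|^2/t^2$ for some $k_1>0$.

Let $W=\int_{X_-}^{X_+}\mathcal E(U|\tilde U)\,dx$. From (15), the bound $\int\sqrt{\mathcal E}\,dx\le C\sqrt{tW}$ and Young's inequality,
$$W'\le-k_1|\dot Y|^2+\frac\varepsilon t\Big(W+\frac{|Y|^2}t\Big).$$
Since $(|Y|^2/t)'\le|\dot Y|^2$, we can apply (13) to $W+k_1|Y|^2/t$. Hence $Y=0$ and $U=U^*$. ∎

## 5. Amplification of one wave packet

From now on assume $\varrho\ge1$. Then $R_\pm\ne0$, since otherwise $\varrho<1$. We decrease $\delta$ so that $R_\pm$ stay away from zero for all the nearby patterns below.

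A *block* is a nonconstant admissible profile whose derivative has compact support. Its *size* is
$$\big(\|\beta'\|_\infty\,\|\,\beta'+|\beta''|\,\|_\infty\big)^{1/2}.$$

**Proposition 7.** *There is $k_2>0$ with the following property. For every $\beta_0\in(0,\delta)$ and $\eta>0$ there is a block of size at most $\eta$, rising from $\beta_0$ to $\beta_0+\Delta$ with $0<\Delta<\eta$, whose entropy $S(x)$ satisfies*
$$\mathrm{TV}(S;\mathcal I)>k_2\,\Delta/\beta_0\tag{18}$$
*on some compact interval $\mathcal I\subset(-\infty,0)$.*

*Proof.* In this proof the coefficients of §2, and $\Gamma$, refer to the Riemann solution of $(U_-,U^{\beta_0})$.

*Step 0: the sum over paths.* Consider words $\alpha=(\alpha_1,\dots,\alpha_l)$ in the letters $\pm$, with $l\ge1$ and $\alpha_1=-$. Set $\alpha_{l+1}=+$ and
$$b_\alpha=\prod_{j=1}^lR_{\alpha_j}\mathsf O_{\alpha_j\alpha_{j+1}}.$$
We claim that, with $k_3>0$ independent of $\beta_0$,
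$$\sum_\alpha|b_\alpha|=\sum_{l\ge1}(\mathsf N^l)_{-+}>K:=k_3/\beta_0.\tag{19}$$
At $\beta_0=0$ we have $\varrho\ge1$ and $|\det\mathsf N|<1$, so $\det(I-\mathsf N)\le0$. Hence $\det(I-\mathsf N)\le C\beta_0$ in general. The off-diagonal entries of $\mathsf N$ are bounded below. So the sum in (19) is either infinite or equal to $\mathsf N_{-+}/\det(I-\mathsf N)$, and (19) follows.

*Step 1: propagation of derivatives.* We use blocks
$$\beta=\beta_0+\epsilon\int_{-\infty}^\xi g_\epsilon,\qquad g_\epsilon(\xi)=g_0(\xi)\,G(\xi/\epsilon)+\lambda g_1(\xi).\tag{20}$$
Here $g_0,g_1\in C_c^\infty$ are nonnegative, $\lambda>0$, and $G\ge0$ is smooth and $1$-periodic with mean $1$. These objects and a final time $t_*$ will be fixed in Step 4, before letting $\epsilon\to0$. The size of the block is $O(\sqrt\epsilon)$.

Up to a time independent of $\epsilon$, the solution between the shocks is the Riemann solution. For $t\le t_*$, (7) shows that its first derivatives on either side of the contact are $O(\sqrt\epsilon)$. So the right sides of (9) with $k=1$ are $O(\epsilon)$.

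Follow characteristics backwards through a bounded number of reflections (10) and (11). This gives $A_1,B_1=O(\epsilon)$. Consequently $S_x$ and $U-\bar U_\pm$ are $O(\epsilon)$, and the right sides of (9) are in fact $O(\epsilon^2)$.

Define the signals arriving at the contact by
$$I_-(\tau)=e^\tau A_1(e^\tau,0-),\qquad I_+(\tau)=e^\tau B_1(e^\tau,0+).$$
Starting from $x=0$ at time $t_2=e^\tau$, follow the acoustic characteristic on side $i$ backwards until it meets the shock, at time $t_1$. Then follow the other acoustic characteristic backwards until it meets $x=0$, at time $t_0=e^{\phi_i(\tau)}$. For $i=+$, let $\chi(\tau)$ be the value of $\xi$ in (6) at the point on the shock.

When $\epsilon=0$ we have $t_2=(1+M_i)t_1$ and $t_0=(1-M_i)t_1$. Thus $\phi_i(\tau)=\tau-d_i$, and $\chi(\tau)=\tau-d_0$ for a constant $d_0$.

Equations (9)–(11) give
$$I_i(\tau)=R_i\sum_j\mathsf O_{ij}\,I_j(\phi_i(\tau))+\mathbf 1_{i=+}\,\Gamma\epsilon\, g_\epsilon(\chi(\tau))+O(\epsilon^2).$$
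After a bounded number of iterations this becomes
$$I_-(\tau)=\Gamma\epsilon\sum_\alpha b_\alpha\, g_\epsilon(\chi_\alpha(\tau))+O(\epsilon^2),\qquad \chi_\alpha=\chi\circ\phi_{\alpha_l}\circ\dots\circ\phi_{\alpha_1}.\tag{21}$$
Only finitely many words contribute.

*Step 2: arrival times to first order.* The functions $(\beta-\beta_0)/\epsilon$ converge uniformly to $\beta^1=\int_{-\infty}^\xi g$, where $g=g_0+\lambda g_1$. This limit does not depend on $G$.

The functions $(U-\bar U_\pm)/\epsilon$ are uniformly Lipschitz on each side of the contact. Any limit $(p^1,u^1,S^1)$ solves the constant-coefficient linearized equations in the two fixed wedges, with the linearized interface and shock conditions and forcing $\beta^1$. That problem has a unique solution vanishing for small $t$, given by characteristics. Hence the whole family converges uniformly, and the limit is linear in $g$.

Let $c^1=c_pp^1+c_SS^1$ and $\sigma_i^1$ be the corresponding first variations of the sound speed and the shock speeds. Along the two legs of the path in Step 1,
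$$\int_{t_0}^{t_1}c\,dt=|s_i(t_1)|=\int_{t_1}^{t_2}c\,dt.$$
Expanding in $\epsilon$ gives $\phi_i=\tau-d_i+\epsilon\phi_i^1+o(\epsilon)$ uniformly, where
$$c_it_0\,\phi_i^1(\tau)=\int_{t_0}^{t_1}c^1dt+e^{-d_i}\int_{t_1}^{t_2}c^1dt-(1+e^{-d_i})\int_0^{t_1}\sigma_i^1dt.\tag{22}$$
The times and legs in (22) are the unperturbed ones. Likewise (6) gives $\chi=\tau-d_0+\epsilon\chi^1+o(\epsilon)$.

Put $d_\alpha=d_0+\sum_{j=1}^l d_{\alpha_j}$. Then
$$\chi_\alpha(\xi+d_\alpha)=\xi+\epsilon\,\Psi_\alpha[g](\xi)+o(\epsilon).\tag{23}$$
Here $\Psi_\alpha[g]$ is the sum of $\phi^1_{\alpha_1},\dots,\phi^1_{\alpha_l},\chi^1$, evaluated at the successive unperturbed times. It is continuous in $\xi$ and linear in $g$.

*Step 3: distinct paths can be separated.* We claim that if $\alpha\neq\alpha'$ and $d_\alpha=d_{\alpha'}$, then $(\Psi_\alpha-\Psi_{\alpha'})[g](0)\ne0$ for some nonnegative $g\in C_c^\infty$.

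Neither word is an initial segment of the other. Let $j$ be the first index where they differ. Let $\tau$ be the common unperturbed argument of $\phi_{\alpha_j}$ and $\phi_{\alpha_j'}$. The terms with index less than $j$ are the same in the two sums.

For small $\omega>0$, choose $\beta^1$ to rise from $0$ to $1$ on $[\tau-d_0-\omega,\ \tau-d_0]$. The linear solution then begins with a left-moving wave that enters through the right shock and first reaches $x=0$ at time $e^{\tau-\omega}$. All terms after the $j$-th have arguments at most $\tau-\min d_\pm$, so they vanish. The difference is therefore $\pm(\phi_+^1-\phi_-^1)(\tau)$.

In (22) for $\phi_\pm^1(\tau)$, all integrands are bounded independently of $\omega$. They are supported on sets of length $O(\omega)$, except on the leg from the right shock to $(e^\tau,0)$. On that leg, outside a set of length $O(\omega)$,
$$S^1=0,\qquad p^1+c_+u^1=0,\qquad p^1-c_+u^1=\sqrt{c_+}\,\Gamma.$$
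Thus $c^1=\frac12c_p\sqrt{c_+}\,\Gamma$ there, which is positive because $c_p>0$. So $(\phi_+^1-\phi_-^1)(\tau)$ has a positive limit as $\omega\to0$. This proves the claim.

*Step 4: choice of the packet.* By (19), choose $d_*$ with $\sum_{d_\alpha\le d_*}|b_\alpha|>K$. There are finitely many pairs $\alpha\ne\alpha'$ with $d_\alpha=d_{\alpha'}\le d_*$. A generic positive combination $g_1$ of the functions from Step 3 satisfies $(\Psi_\alpha-\Psi_{\alpha'})[g_1](0)\ne0$ for all these pairs.

Choose an open interval $J\ni0$ on which none of these differences vanishes. Take it so short that $J+d_\alpha$ and $J+d_{\alpha'}$ are disjoint whenever $d_\alpha\le d_*$ and $d_{\alpha'}\ne d_\alpha$. Choose $g_0\in C_c^\infty(J)$ nonnegative with integral $1$, and choose $t_*$ with $\log t_*>d_*+\sup J$.

By linearity and Fubini's theorem, for almost every $\lambda>0$ all the pairs satisfy
$$(\Psi_\alpha-\Psi_{\alpha'})[g_0+\lambda g_1](\xi)\notin\mathbb Z\qquad\text{for a.e. }\xi\in J.\tag{24}$$
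Insert (20) and (23) into (21), and average over the fast variable $\xi/\epsilon$. This gives
$$\liminf_{\epsilon\to0}\frac1{\Gamma\epsilon}\int_{-\infty}^{\log t_*}|I_-|\,d\tau\ \ge\ \sum_{d\le d_*}\int_Jg_0(\xi)\int_0^1\Big|\sum_{d_\alpha=d}b_\alpha\, G\big(y+\Psi_\alpha[g](\xi)\big)\Big|\,dy\,d\xi-C\lambda,$$
where $C$ is independent of $\lambda$ and $G$. Fix $\lambda$ satisfying (24), with $C\lambda<K/2$ and $\lambda\int g_1<1$.

Now let the support of $G$ shrink to the integers. By (24), for almost every $\xi$ the translates of $G$ in each inner sum eventually have disjoint supports. By dominated convergence, the sum of integrals tends to $\sum_{d_\alpha\le d_*}|b_\alpha|>K$. So we can fix $G$ such that, for all small $\epsilon$,
$$\int_0^{t_*}|A_1(t,0-)|\,dt=\int_{-\infty}^{\log t_*}|I_-|\,d\tau\ge\tfrac12\Gamma K\epsilon,\qquad \Delta\le2\epsilon.\tag{25}$$

*Step 5: the left shock records the signal.* The state ahead of the left shock is constant. Along this shock $DS=S'(p)\,Dp$ with $S'(p)>0$, and
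$$2Dp=\sqrt c\,\big((1+M)A_1+(1-M)B_1\big)=\sqrt c\,(1+M)(1+R^{-1})A_1.$$
The last coefficient is bounded away from zero.

Along characteristics from this shock to $x=0$, $A_1$ changes by $O(\epsilon^2)$. The map from departure time to arrival time has derivative $1+M_-+O(\epsilon)$. Hence (25) gives $\int_0^{t_*}|DS|\,dt\ge k_4K\epsilon$ for small $\epsilon$, with $k_4>0$ independent of $\beta_0$. Since $S$ is constant near $0-$, this proves (18). ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** We first show that (18) is stable. For each block of Proposition 7 there is $L$ such that (18) holds for every admissible profile that agrees with the block on $[-L,L]$.

Suppose not, and take counterexamples with $L\to\infty$. By (7), a subsequence of their solutions converges to a regulated entropy solution with the datum of the block. The entropies converge uniformly on $\mathcal I$. By Proposition 6 the limit is the solution of the block, so lower semicontinuity of the variation contradicts (18).

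Fix a large $j_0$. For each $j\ge j_0$, apply Vitali's covering theorem to the ranges $[\beta_0,\beta_0+\Delta]$ of the blocks of size at most $2^{-j}$ given by Proposition 7. We obtain finitely many such blocks with disjoint ranges in $(2^{-j-1},2^{-j})$, of total length at least $2^{-j-2}$. Their lower bounds in (18) add up to at least $k_2/4$.

Fill the remaining ranges with slowly varying blocks, also of size at most $2^{-j}$. This gives a sequence of blocks $\beta_1,\beta_2,\ldots$ whose ranges tile $(0,2^{-j_0}]$ from the top down. Their sizes tend to zero, and the sum of the lower bounds (18) is infinite.

Translate the $m$-th block by $\xi_m$, with $\xi_m\to-\infty$, and join the translates into one nondecreasing profile $\beta$. Choose the gaps $\xi_m-\xi_{m+1}$ so large that the following hold.

- For each block that comes from Proposition 7, the profile agrees with its translate on $[\xi_m-L_m,\xi_m+L_m]$. The corresponding intervals $e^{\xi_m}\mathcal I_m$ are disjoint and tend to $0$.
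- From the start of block $m$ to the start of block $m-1$, the functions $n_1,n_2$ are bounded by the corresponding sup norms of block $m$. The exponential weights in their definition make this possible.

Then $\beta$ is admissible, and $n(\xi)\to0$ as $\xi\to-\infty$. Propositions 5 and 6 give the unique regulated solution. Property 2 follows from (7) and the monotonicity of $\beta$.

By the stability of (18) and scale invariance, $\mathrm{TV}(S;(-y,0))=\infty$ for every $y>0$. For $t>0$ the pressure is Lipschitz between the shocks, so $v$ has infinite variation there. This is property 3.

Finally, $\mathrm{TV}(U_0;(0,\infty))\le C2^{-j_0}$. The statement about $\gamma_*$ is Lemma 4. ∎

**Proof of Theorem 1.** Here $\kappa\le1/201$. Take intermediate pressure $1$, and take $U_\pm$ on the isentrope $pv^\gamma=1$ with
$$p_-=\kappa/10,\qquad p_+=\kappa/200.$$
Choose $u_--u_+=\varphi_-+\varphi_+$, where $\varphi_\pm=(1-p_\pm)/\sigma_\pm$ are the velocity jumps in (3).

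By (4), $M_\pm^2\le1.1\kappa<1/144$. Hence $\zeta_\pm>6$ and $|R_\pm|>5/7$. By (3),
$$\frac{c_-^2}{c_+^2}=20^{1/\gamma}\cdot\frac{201}{220}\cdot\frac{1+\kappa p_-}{1+\kappa p_+}\in(16,25).$$
So $3/5<|r|<2/3$, and $|r|+\sqrt{1-r^2}>7/5$. Therefore $\varrho>1$. Let $U_0$ be the datum constructed in the proof of Theorem 2.

It remains to reach $U_0$ from Lipschitz data. On the isentrope put
$$h(p)=\int_0^p\frac{dp}c=\frac{\sqrt{1-\kappa^2}}{\kappa}\sqrt{\theta},$$
and write $h_\pm,\theta_\pm$ for the values at $U_\pm$. Formula (3) gives
$$\tfrac12\sqrt{\theta_\pm/p_\pm}<\varphi_\pm<\sqrt{\theta_\pm/p_\pm}.$$
Since $200\kappa<1-\kappa^2$, it follows that $\varphi_\pm<h_\pm$. Also $0<h_--h_+\le\sqrt{\theta_-}\log20<\varphi_-$. Consequently
$$h_c:=\tfrac12(h_-+h_+-\varphi_--\varphi_+)\in(0,h_+).$$
Let $U_c$ be the state on the isentrope with $h=h_c$ and $u_c=u_--h_-+h_c=u_++h_+-h_c$.

For $t<0$, define the solution from left to right as follows:

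- the constant state $U_-$;
- a centered compression wave, with $c=x/t$ and $u-h$ constant, leading to $U_c$;
- the constant state $U_c$;
- a centered compression wave, with $c=-x/t$ and $u+h$ constant, leading to $U_+$;
- the simple wave $U^{\beta(\xi)}$ on the lines $x=e^\xi+|t|\,c(U^{\beta(\xi)})$.

Because $\beta$ is nondecreasing, the last family of lines does not cross, and $|c_x|\le1/|t|$ everywhere. This is a locally Lipschitz isentropic solution with uniformly bounded variation. It converges to $U_0$ in $L^1_{\rm loc}$ as $t\uparrow0$.

Continue it for $t>0$ by Theorem 2. Uniqueness follows from (C2) for $t<0$ and from Proposition 6 afterwards. ∎

## 7. Proof of Theorem 3

This section is independent of §§2–6. Put
$$dy=a\,dx,\qquad \ell=\gamma^{-1/2}p^{-(\gamma+1)/(2\gamma)},\qquad h=\int_1^p\ell\,dp,\qquad w=\sqrt a\,h+\frac u{\sqrt a},\qquad z=\sqrt a\,h-\frac u{\sqrt a}.$$
Regard $\ell$ as a function of $h$, so that $\ell'<0$. For smooth solutions, (2) becomes
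$$w_y+\ell(h)w_t=\mu z,\qquad z_y-\ell(h)z_t=\mu w,\qquad \mu=\tfrac12(\log a)_y.\tag{26}$$

We first construct a linear amplifier. Expansions over reflection paths, and their relation to alternating permutations, appear in [8].

**Lemma 8.** *Let $K,\eta_1>0$. There is $\mu\in C_c^\infty(0,1)$ with*
$$\int|\mu|=\frac\pi2,\qquad \int\mu=0,\qquad \sup_y\Big|\int_0^y\mu\Big|\le\eta_1,$$
*and a smooth time-periodic solution of (26) with $\ell\equiv1$, such that $w(\cdot,0)=0$ and the functions $F=z(\cdot,0)$, $G=z(\cdot,1)$ satisfy*
$$G>0,\qquad \operatorname{mean}G=\operatorname{mean}F=1,\qquad \operatorname{mean}|F|\ge K.$$

*Proof.* Let $N$ be large and even, and put $m=\pi/(2N)$ and $m_j=(-1)^jm$. Choose rationally independent points $0<y_1<\dots<y_N<1$ with gaps at least $1/(2N)$.

We first take $\mu=\sum m_j\delta_{y_j}$. This means that $(w,z)$ is multiplied across $y_j$ by
$$\begin{pmatrix}\cosh m_j&\sinh m_j\\ \sinh m_j&\cosh m_j\end{pmatrix}.$$
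A wave is then transmitted with coefficient $\operatorname{sech}m$. It is reflected with coefficient $\tanh m_j$ if it arrives from the right, and $-\tanh m_j$ if it arrives from the left.

A pulse $G_0$ entering at $y=1$ leaves at $y=0$ as
$$F_0(t)=\sum_Pb_P\,G_0(t-1-d_P).$$
The sum runs over paths $P$ with turning indices $j_1<k_1>j_2<\dots<k_l$. The delay is $d_P=2\sum_i(y_{k_i}-y_{j_i})$, and $b_P$ is the product of the coefficients along the path. Only finitely many paths have delay below any given bound.

Call a path *simple* if its $2l$ turning indices are distinct. By rational independence, two simple paths with equal delay have the same sets $\{j_i\}$ and $\{k_i\}$. Their coefficients $b_P$ therefore have the same sign.

Fix $l$ and let $N\to\infty$. A path has at most $(2l+1)N$ transmissions, whose product tends to $1$. There are $\binom N{2l}\mathsf E_{2l}$ simple paths, where $\mathsf E_{2l}$ counts the alternating permutations of $2l$ letters. So their total weight $\sum|b_P|$ tends to $(\pi/2)^{2l}\mathsf E_{2l}/(2l)!$. The nonsimple paths have total weight $O_l(1/N)$.

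By André's formula $\sum_l\mathsf E_{2l}x^{2l}/(2l)!=\sec x$, the sum of these limits diverges. Choose $l_0$ so that the sum over $l\le l_0$ exceeds $2K+2$. Paths with $l\le l_0$ have $d_P\le d_*:=2l_0$.

Any path with $d_P\le d_*$ has total length at most $d_*+1$. The total weight of such paths with $2l\ge2$ turning points is therefore at most
$$e^{4\pi(d_*+1)}\,Nm\,\Big(2m\sum_{i\ge1}e^{-2\pi i/N}\Big)^{2l-1}\le2e^{4\pi(d_*+1)}\,2^{1-2l}.$$
This is summable in $l$, uniformly in $N$. Hence the total weight of all nonsimple paths with $d_P\le d_*$ tends to zero. Fix $N$ large, with $m\le\eta_1$. Then a sufficiently narrow pulse $G_0\in C_c^\infty$, with $G_0\ge0$ and $\int G_0=1$, gives $\|F_0\|_{L^1}>2K+1$.

By conservation of energy, $F_0\in L^2$. Solving from $y=0$ to $y=1$ gives $\hat G_0=\mathsf a\,\hat F_0$, where $\mathsf a$ is a finite sum of imaginary exponentials. For time-harmonic solutions $|z|^2-|w|^2$ is independent of $y$, so $|\mathsf a|\ge1$. Thus $F_0$ is a Schwartz function.

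Periodize $F_0$ and $G_0$ with a large period, and normalize their means to $1$. Then average with the stationary solution, for which $F=G=1$. This gives $G\ge\frac12$ and $\operatorname{mean}|F|\ge K$.

Finally, mollify the point masses and keep $F$ fixed. The multipliers $\mathsf a$ converge at each frequency and are bounded by $e^{\pi/2}$. So $G$ converges uniformly and stays positive. Its mean stays $1$, because $\int\mu=0$. ∎

**Proof of Theorem 3.** Fix $\eta_1\ll\min\{\eta,1\}$ and $K>4V/\eta_1$. Take $\mu,F,G$ from Lemma 8, and put $a=\exp(2\int_0^y\mu)$. Then $\mathrm{TV}(\log a)=\pi$, and $a=1$ outside $0<y<1$. We will let a parameter $\epsilon$ tend to $0$. Constants may depend on $\mu$ and $F$, but not on $\epsilon$.

*The transmitted signal.* Put $\tau_1=-1/\epsilon$ and $\tau_0=\tau_1e^{\eta_1/\epsilon}$. Let $\psi$ be a smooth cutoff, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\tau\le\tau_1/2$ define
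$$Z(\tau)=\int_{-\infty}^\tau\psi(s-\tau_0)\,\frac{\epsilon}{|s|}\,F(s)\,ds,\qquad t(\tau)=\int_{\tau_0}^\tau\ell\big(Z(s)/2\big)\,ds.$$
Averaging over periods gives
$$|Z|\le\eta_1+o(1),\qquad \int_{-\infty}^{\tau_1}|Z'|\,d\tau\ge K\eta_1-o(1).\tag{27}$$
On $y=0$ prescribe $w=0$ and $z(t(\tau),0)=Z(\tau)$. Put $t_1=t(\tau_1)$.

*The slab $0\le y\le1$.* Solve (26) with $y$ as the evolution variable. In a bounded time window around $t_*=t(\tau_*)$, the data differ from the constant $Z(\tau_*)$ by $O(\epsilon_*)$ in $C^2$, where $\epsilon_*=\epsilon/|\tau_*|$. Constant data give a stationary solution with constant $h$ and $u$. By (C1) and finite propagation speed, the solution exists across the slab and is within $O(\epsilon_*)$ of that stationary solution in $C^2$.

It follows that $(w_t,z_t)/\epsilon_*$ solves the linear system with $\ell=\ell_*:=\ell(Z(\tau_*)/2)$, up to an error $O(\epsilon_*)$. If $\tau_*\ge\tau_0+C$, its data at $y=0$ are
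$$\Big(0,\ \ell_*^{-1}F\big(\tau_*+(t-t_*)/\ell_*\big)+O(\epsilon)\Big).$$
Therefore $z_t(t_*,1)=\epsilon_*\ell_*^{-1}\big(G(\tau_*)+O(\epsilon)\big)>0$.

The solution vanishes in the slab for $t\le t_0+1$, for some $t_0<0$ independent of $\epsilon$. On $y=0$ and $y=1$, for $t_0\le t\le t_1$, we have shown that
$$|w_t|+|z_t|\le\frac{C\epsilon}{1+t_1-t},\qquad\text{and}\qquad z_t(t,1)>0\ \text{ for }t\ge C.\tag{28}$$
Moreover $w=O(\epsilon)$ and $z=Z+O(\epsilon)$ on $y=1$.

*The region $y<0$.* Continue the solution as a simple wave with $w=0$. By (28), its straight characteristics do not cross up to time $t_1$.

*The region $y>1$.* Solve (26) on $t_0\le t\le t_1$, again with $y$ as the evolution variable. On $t=t_0$ prescribe $w=0$. On $t=t_1$ prescribe a smooth $z$ that is nondecreasing in $y$, eventually constant, has increment at most $\epsilon$, and is compatible to all orders at $y=1$. This is possible because $z_y=\ell z_t>0$ at that corner.

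Here $\mu=0$, so $w$ and $z$ are constant along their characteristics. With $k=-\ell'/(2\sqrt\ell)>0$, Lax's Riccati equations [12] along the respective characteristics are
$$\frac d{dy}\big(\sqrt\ell\,w_t\big)=k\big(\sqrt\ell\,w_t\big)^2,\qquad \frac d{dy}\big(\sqrt\ell\,z_t\big)=-k\big(\sqrt\ell\,z_t\big)^2.$$
A $w$-characteristic starting at $(t,1)$ leaves the region after a distance $O(t_1-t)$, so (28) keeps $w_t$ bounded on it. Those starting on $t=t_0$ carry $w_t=0$. A $z$-characteristic either starts with $z_t\ge0$, or starts with $z_t=O(\epsilon)$ and leaves after a bounded distance. So all first derivatives stay bounded. By (C1) the solution is smooth for all $y\ge1$. It is constant for large $y$.

*Conclusion.* Everywhere $|a-1|+|p-1|+|u|\le C_\gamma\eta_1+o(1)$, with $C_\gamma$ depending only on $\gamma$.

At time $t_0$ we have $w=0$ everywhere and $z=0$ for $y\le1$. By (28), the variation of $z$ on $y\ge1$ is at most $\eta_1+o(1)$. Hence $\mathrm{TV}(p,u)(t_0)\le\eta$ for small $\epsilon$.

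At time $t_1$, the simple wave on $y<0$ has $u=-z/2$ and carries the whole signal $Z$ on $\tau\le\tau_1$. By (27),
$$\mathrm{TV}\,u(t_1)\ge\tfrac12K\eta_1-o(1)>V.$$
A translation and dilation of $(t,x)$ turn $[t_0,t_1]$ into $[0,1]$. ∎
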